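\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\spl}{\operatorname{split}}
\newcommand{\dist}{\operatorname{dist}}

\title[Maximal operators and the splitting number]{Planar directional maximal operators:\\ dependence on the splitting number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kroc, Lee and Pramanik, completing work of Bateman, showed that the maximal operator over planar segments with slopes in $\Omega$ is bounded on $L^p$ exactly when the splitting number $N$ of $\Omega$ is finite. We give a quantitative form of this dichotomy. The weak $(2,2)$ norm is $O(N^{1/2})$, the $L^p$ norm is $O(N^{1/p})$ for $p>2$, and Kakeya-type sets compress area by a factor $O(N)$. All three bounds are best possible.

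In the other direction, the known constructions compress area by a factor $\log N$. We construct slope sets with splitting number $N$ for which rectangles of equal length cannot be compressed by more than $O(\log^2N)$. We deduce that, even when all lengths are allowed, the splitting number does not determine the order of the norm.
\end{abstract}

\maketitle

\section{Introduction}

The boundedness of a directional maximal operator is decided by the way its slopes cluster. This article asks how large the operator is when it is bounded.

Let $\Omega\subseteq[0,1)$; a general slope set reduces to finitely many of these by rotation. Write $x=(t,y)\in\R^2$ and
\[
A_{\omega,\ell}f(x)=\frac1{2\ell}\int_{-\ell}^{\ell}f(x+s(1,\omega))\,ds .
\]
The directional maximal operator and its single-length version are
\[
D_\Omega f=\sup_{\omega\in\Omega,\ \ell>0}A_{\omega,\ell}|f|,
\qquad D^1_\Omega f=\sup_{\omega\in\Omega}A_{\omega,1}|f|.
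\]
Let $M_\Omega$ be the maximal operator over centred rectangles whose long side has slope in $\Omega$. Let $V_r$ be the vertical average over $[y-r,y+r]$, and $V$ the uncentred vertical maximal operator. For continuous $f$,
\begin{equation}\label{DM}
D_\Omega f\le M_\Omega f\lesssim D_\Omega Vf .
\end{equation}
We write $\|\cdot\|_w$ for the norm from $L^2$ to $L^{2,\infty}$. Implicit constants are absolute unless indicated.

Fix a large constant $A_0$. For a rectangle $R$, let $A_0R$ be the concentric rectangle of the same width and $A_0$ times the length. The \emph{compression ratio} of $\Omega$ is
\[
\mathcal K(\Omega)=\sup\Big|\bigcup A_0R\Big|\Big/\Big|\bigcup R\Big|,
\]
over finite families of rectangles with slopes in $\Omega$. Define $\mathcal K^1(\Omega)$ in the same way with rectangles of length one. Testing on the indicator of $\bigcup R$ gives
\begin{equation}\label{test}
\mathcal K(\Omega)\lesssim\|D_\Omega\|_w^2,\qquad
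\mathcal K(\Omega)^{1/p}\lesssim\|D_\Omega\|_{p\to p},
\end{equation}
and likewise for $\mathcal K^1$ and $D^1$.

\subsection{Formulation of the problem}

Call a singleton \emph{full of height $0$}. Call a set \emph{full of height $h$} if it is the union of two full sets of height $h-1$ that lie in the two halves of a half-open dyadic interval. The \emph{splitting number} $\spl(\Omega)$ is the supremum of the heights of the full subsets of $\Omega$. This is Bateman's splitting number \cite{Ba} of the binary tree of $\Omega$. It is at most $\log_2\#\Omega$, and it equals $1$ for the infinite set $\{2^{-j}:j\ge1\}$.

Kroc, Lee and Pramanik \cite{KLP} repaired a gap in \cite{Ba} found by Hagelstein, Radillo-Murguia and Stokolos. They proved that, for $1<p<\infty$, the following are equivalent: $D_\Omega$ is bounded on $L^p$; $\Omega$ admits no Kakeya-type sets; $\Omega$ is admissible lacunary of finite order; $\spl(\Omega)<\infty$. A deterministic proof of the dichotomy, extended to convex bases, is given in \cite{Conv}.

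\begin{quote}\emph{Question: If $\spl(\Omega)=N$, how large and how small can $\mathcal K(\Omega)$ and the norm of $D_\Omega$ be?}\end{quote}

\subsection{History and the main results}

For finite $\Omega$, Katz \cite{Ka} proved the sharp bound $\|D_\Omega\|_w\lesssim(\log\#\Omega)^{1/2}$. Str\"omberg \cite{St} had treated equispaced slopes. Alfonseca, Soria and Vargas \cite{ASV1,ASV2} developed almost-orthogonality principles whose weak-type form recovers this bound up to iterated logarithms; see the survey \cite{DP}.

For sets lacunary of order $N$, the strong $L^2$ norm is $O(N)$, and this is sharp \cite{ASV2,KL}. Interpolation then gives $O(N^{2/p})$ on $L^p$. Karagulyan's argument \cite{Kar} gives $O(N^{1/2})$ on $L^2$ for the single-length operator.\footnote{The result in \cite{Kar} is stated for all lengths, but the proof fixes the length. For $2^N$ equispaced slopes, the strong $L^2$ norm of $D_\Omega$ is of order $N$.} Our first theorem gives the sharp growth for all lengths.

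\begin{theorem}\label{upper}
Let $\Omega\subseteq[0,1)$ have splitting number $N$, where $1\le N<\infty$, and let $2<p<\infty$. For $T=D_\Omega$ or $M_\Omega$,
\[
\|T\|_w\lesssim N^{1/2},\qquad \|T\|_{p\to p}\lesssim_pN^{1/p},\qquad \mathcal K(\Omega)\lesssim N .
\]
\end{theorem}

This contains Katz's theorem. Perron trees give $\mathcal K\gtrsim\log n$ for $n$ equispaced slopes \cite[\S2]{DP}, so all three bounds are attained by $2^{-N}\mathbb Z\cap[0,1)$. For the same sets the $L^p$ norm is exponential in $N$ when $p<2$. The range of $p$ is therefore also optimal.

As for lower bounds, the construction in \cite[Chapters 6 and 9]{KLP}, which extends that of Bateman and Katz \cite{BK}, gives
\begin{equation}\label{lower}
\mathcal K^1(\Omega)\gtrsim\log\spl(\Omega).
\end{equation}
One might expect that a better construction would replace $\log N$ by $N$, or at least by a power of $N$. This is not so.

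\begin{theorem}\label{thin}
For every $N\ge2$ there is a set $\Sigma_N$ with splitting number $N$ such that
\[
\|D^1_{\Sigma_N}\|_w\lesssim\log N,\qquad\text{and hence}\qquad \mathcal K^1(\Sigma_N)\lesssim\log^2N .
\]
\end{theorem}

\begin{theorem}\label{alllengths}
For every $\varepsilon>0$ there is a finite nonempty set $\Omega$ with $\|D_\Omega\|_w^2\le\varepsilon\,\spl(\Omega)$.
\end{theorem}

Thus none of the inequalities in Theorem \ref{upper} can be reversed for all $\Omega$. Among sets with splitting number $N$, the largest value of $\mathcal K^1$ has order $N$, and the smallest lies between $c\log N$ and $C\log^2N$. We do not determine the exact power of the logarithm. When all lengths are allowed, we obtain only Theorem \ref{alllengths}, and not a logarithmic bound. The estimate \eqref{lower} is not used in our proofs.

\subsection{Main innovations}

The proof of Theorem \ref{upper} starts from a $TT^*$ argument in which segments are ordered by length, in the tradition of \cite{St,Ka,ASV1}. The interactions fall into $O(N)$ groups. Adding weak-type bounds for the groups would cost a factor $\log N$. Instead we obtain strong bounds outside a single exceptional set, defined by the vertical maximal function. The key observation is that, for a superposition of segments with positive slopes, the horizontal and vertical Hilbert transforms agree up to sign and an $L^2$ error.

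For Theorem \ref{thin} we split one slope at a time, in depth-first order, and let the new gap tend to zero. Two families of parallel strips with different slopes cannot tile many vertical lines. Each splitting therefore increases either an entropy or a variance, and the total increase is $O(\log N)$. The use of weak limits follows the method of compensated compactness.

\subsection{An application}

We recall the classes of \cite{KLP}. Sets in $\Lambda(0,\lambda)$ have at most one point. A set $U$ lies in $\Lambda(N,\lambda)$ if there is a monotone sequence $a_j\to\alpha$, with $|a_{j+1}-\alpha|\le\lambda|a_j-\alpha|$, such that $U\subseteq[\inf a_j,\sup a_j]$ and $U$ meets each gap $[a,b)$ between neighbouring terms in a set of $\Lambda(N-1,\lambda)$. The class $\Lambda(N,\lambda;R)$ consists of the sets covered by $R$ members of $\Lambda(N,\lambda)$. The bound in \cite[Theorem 3.4]{KLP} has the form $R\,C(p,N,\lambda)$. For $p>2$ we find the exact dependence on $N$, $\lambda$ and $R$.

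\begin{corollary}\label{cor}
For $N,R\ge1$, $\frac12\le\lambda<1$ and $2<p<\infty$,
\[
\sup\big\{\|D_\Omega\|_{p\to p}:\Omega\subseteq[0,1),\ \Omega\in\Lambda(N,\lambda;R)\big\}
\approx_p\Big(N\log\frac1{1-\lambda}+\log R\Big)^{1/p}.
\]
\end{corollary}

\subsection{Roadmap of the proofs}

Sections \ref{s2} and \ref{s3} are independent and prove Theorems \ref{upper} and \ref{thin}. Section \ref{s4} combines them to prove Theorem \ref{alllengths}. The appendix proves Corollary \ref{cor}.

\section{The sharp upper bound}\label{s2}

\subsection{Reduction to interactions between slopes}\label{setup}

By standard approximation we may assume that $\Omega$ is finite, that $\ell$ ranges over finitely many powers of $2$, and that $f\ge0$ is continuous with compact support. Partition $E=\{\max A_{\omega,\ell}f>\lambda\}$ into sets $E_{\omega,\ell}$ on which $A_{\omega,\ell}f>\lambda$.

Fix an even Schwartz function $\zeta\ge0$ with $\zeta\ge1$ on $[-4,4]$ and $\widehat\zeta$ supported in $[-1,1]$. Put
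\[
B_{\theta,L}g(x)=\int g(x+Ls(1,\theta))\zeta(s)\,ds .
\]
For $P\subseteq\Omega$, let $E_P$ be the union of the $E_{\theta,L}$ with $\theta\in P$, and let
\[
F_P=\sum_{\theta\in P}\sum_LB_{\theta,L}1_{E_{\theta,L}},\qquad F=F_\Omega .
\]
Then $\|F_P\|_1\lesssim|E_P|$. For a large absolute constant $C_0$, the complement of
\[
S=\{VF\le C_0\}
\]
therefore has measure at most $|E|/2$. A prime on a subset of $E$ denotes its intersection with $S$. Define
\[
\Gamma(\omega,\theta)=\sum_{\ell\le L}\int_{E'_{\omega,\ell}}A_{\omega,\ell}A_{\theta,L}1_{E_{\theta,L}} .
\]
Let $g=\sum A_{\omega,\ell}1_{E'_{\omega,\ell}}$. Then $\lambda|E|/2\le\langle f,g\rangle$ and $\|g\|_2^2\le2\sum_{\omega,\theta}\Gamma(\omega,\theta)$.

Since $s(1,\omega)=s(1,\theta)+s(0,\omega-\theta)$, on nonnegative functions we have
\begin{equation}\label{vert}
A_{\omega,\ell}A_{\theta,L}\le2V_{\ell|\omega-\theta|}A_{\theta,2L}\qquad(\ell\le L),
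\end{equation}
where $V_0$ is the identity. In particular $\sum_\omega\Gamma(\omega,\omega)\lesssim\|F\|_1\lesssim|E|$. Hence
\begin{equation}\label{red}
\lambda^2|E|\lesssim\Big(1+\frac1{|E|}\sum_{\omega\ne\theta}\Gamma(\omega,\theta)\Big)\|f\|_2^2 .
\end{equation}

Say that $\alpha\in\R$ \emph{separates} two distinct slopes $\omega,\theta$ if
\[
|\omega-\theta|\ge\tfrac12\max(|\omega-\alpha|,|\theta-\alpha|).
\]
This holds, for instance, when $\alpha$ lies between them.

\begin{lemma}\label{pairs}
If $\Omega$ is finite and $\spl(\Omega)\le N$, there are finitely many pairs $(P_i,\alpha_i)$, with $P_i\subseteq\Omega$ and $\sum_i1_{P_i}\le3N$, such that any two distinct slopes of $\Omega$ lie in some $P_i$ and are separated by $\alpha_i$.
\end{lemma}

\begin{proposition}\label{centre}
Let $P\subseteq\Omega$ and $\alpha\in\R$. The sum of $\Gamma(\omega,\theta)$ over the pairs in $P$ separated by $\alpha$ is $O(|E_P|)$.
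\end{proposition}

\begin{proof}[Proof of Theorem \ref{upper}, assuming these two statements]
They give $\sum_{\omega\ne\theta}\Gamma(\omega,\theta)\lesssim\sum_i|E_{P_i}|\le3N|E|$. By \eqref{red}, $\|D_\Omega\|_w\lesssim N^{1/2}$. The remaining bounds follow from \eqref{DM}, \eqref{test} and interpolation with $L^\infty$.
\end{proof}

\subsection{Proof of Lemma \ref{pairs}}

We use induction on $N$, the case $N=0$ being empty. As observed in \cite{Ba}, the dyadic intervals $Q$ with $\spl(\Omega\cap Q)=N$ form a chain, because two disjoint ones would produce a full set of height $N+1$. The chain is finite. Extend it, by passing to left halves, to $[0,1)=Q_0\supset Q_1\supset\cdots$ with $|Q_k|=2^{-k}$ and $\bigcap Q_k=\{\alpha\}$. The intervals $W=Q_{k-1}\setminus Q_k$ partition $[0,1)\setminus\{\alpha\}$ and satisfy
\[
\spl(\Omega\cap W)\le N-1,\qquad\dist(W,\alpha)\le|W|.
\]
Take the pair $(\Omega,\alpha)$, the pairs $(\Omega\cap(W\cup W'),e)$ for intervals $W,W'$ with a common endpoint $e$, and the pairs given by induction for each $\Omega\cap W$. Each slope is used at most $3+3(N-1)$ times.

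The only case needing verification is that $\omega,\theta$ lie on the same side of $\alpha$, with a whole interval $W$ between them. Then
\[
|\omega-\theta|\ge|W|\ge\dist(W,\alpha)\ge\min(|\omega-\alpha|,|\theta-\alpha|),
\]
so $\alpha$ separates them. \qed

\subsection{Two lemmas on Hilbert transforms}

Let $M$ and $H$ be the uncentred maximal operator and the Hilbert transform on $\R$. The first lemma uses classical arguments.

\begin{lemma}\label{oned}
Let $0\le h\in L^1\cap L^2(\R)$, and let $Z\subseteq\R$ be measurable. Then
\begin{align}
\int_ZMh&\lesssim|Z|+\|h\|_1+\int_Z\big(h^2+(Hh)^2\big),\label{MH}\\
\int_{\{Mh\le C_0\}}\big(h^2+(Hh)^2\big)&\lesssim\|h\|_1.\label{HM}
\end{align}
\end{lemma}

\begin{proof}
Let $\Phi$ be the holomorphic extension of $h+iHh$ to the upper half-plane, so that $\operatorname{Re}\Phi\ge0$. For $\tau\ge1$, the harmonic function $u=\operatorname{Re}\,(1+\tau^{-1/2}\Phi)^{-1}$ takes values in $[0,1]$. Its boundary values are at least $\frac12$ where $|\Phi|^2\le\tau$.

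Suppose that $h$ has average greater than $\tau$ on an interval $I$ with centre $c$. Then $\operatorname{Re}\Phi(c+i|I|)\gtrsim\tau$, and so
\[
|I\cap\{|\Phi|^2\le\tau\}|\lesssim|I|\,u(c+i|I|)\lesssim\tau^{-1/2}|I|.
\]
A compact subset of $\{Mh>\tau\}$ can be covered by such intervals with overlap at most two. Their total length is at most $2\|h\|_1/\tau$. Therefore
\[
|Z\cap\{Mh>\tau\}|\le|Z\cap\{|\Phi|^2>\tau\}|+C\tau^{-3/2}\|h\|_1 .
\]
Integrating over $\tau\ge1$ proves \eqref{MH}.

For \eqref{HM}, the term $h^2$ is harmless since $h\le Mh$. Take the Calder\'on--Zygmund decomposition $h=h_0+h_1$ at height $3C_0$, with intervals $Q$. Then $\|Hh_0\|_2^2\lesssim\|h\|_1$. The set $\{Mh\le C_0\}$ misses every $3Q$, so $|Hh_1|\lesssim\sum_Q(M1_Q)^2$ on it. By the Fefferman--Stein inequality, the square of this sum has integral $O(\sum|Q|)=O(\|h\|_1)$.
\end{proof}

Let $H_1$ and $H_2$ be the Hilbert transforms in $t$ and in $y$.

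\begin{lemma}\label{switch}
Let $G=\sum B_{\theta,L}g_{\theta,L}$ be a finite sum in which $\theta>0$ and $g_{\theta,L}\ge0$. Then $\|H_1G+H_2G\|_2\lesssim\|\sum g_{\theta,L}\|_2$.
\end{lemma}

\begin{proof}
The multiplier of $H_1+H_2$ vanishes where $\xi_1\xi_2<0$. Elsewhere, $\widehat\zeta(L\xi_1+L\theta\xi_2)\ne0$ forces $L\theta|\xi_2|\le1$. Fix a smooth $\chi$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Without changing $(H_1+H_2)G$, we may replace $B_{\theta,L}$ by the operator with multiplier
\[
\widehat\zeta(L\xi_1+L\theta\xi_2)\,\chi(L\theta\xi_2).
\]
This is one fixed Schwartz function evaluated at $(L\xi_1,L\theta\xi_2)$. The adjoints of all these operators are therefore dominated by the strong maximal operator. The lemma follows by duality.
\end{proof}

\subsection{Proof of Proposition \ref{centre}}

The shear $(t,y)\mapsto(t,y-\alpha t)$ preserves area and commutes with $V$, so we may assume that $\alpha=0$.

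Consider first the separated pairs with $|\theta|\le|\omega|$. For these, $\frac12|\omega|\le|\omega-\theta|\le2|\omega|$. By \eqref{vert}, the sum over $\theta$ and $L$ of the integrands on $E'_{\omega,\ell}$ is
\[
\lesssim V_{2\ell|\omega|}F\le C_0 .
\]
These pairs contribute $O(|E_P|)$.

If instead $|\theta|>|\omega|$, write $(1,\omega)=\beta(1,0)+(1-\beta)(1,\theta)$. Here $\beta=1-\omega/\theta\in[\frac12,2]$, and so
\[
A_{\omega,\ell}A_{\theta,L}\le2A_{0,\beta\ell}A_{\theta,2L}\lesssim A_{0,2\ell}B_{\theta,L}.
\]
By reflection it suffices to treat $\theta>0$. With $G=F_{P\cap(0,\infty)}$, the contribution is $\lesssim\int_{E'_P}D_{\{0\}}G$. Apply \eqref{MH} on horizontal lines, and then Lemma \ref{switch}:
\[
\int_{E'_P}D_{\{0\}}G\lesssim|E_P|+\int_S\big(G^2+(H_1G)^2\big)
\lesssim|E_P|+\int_S\big(G^2+(H_2G)^2\big).
\]
Since $G\le F$, we have $VG\le C_0$ on $S$. By \eqref{HM} on vertical lines, the last integral is $O(\|G\|_1)=O(|E_P|)$. \qed

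\section{Slope sets with little compression}\label{s3}

\subsection{The slope set}

Take the complete binary tree of depth $N$, and let $v',v''$ denote the left and right children of $v$. List the non-leaf vertices as $v_1,\dots,v_{2^N-1}$ in depth-first order: a vertex, then its left subtree, then its right subtree. We will choose powers of two with
\[
\delta_1\le2^{-10},\qquad\delta_{s+1}\le\delta_s/16 .
\]
The root has slope $0$. For $v=v_s$, put $\omega_{v'}=\omega_v$ and $\omega_{v''}=\omega_v+\delta_s$. The set $\Sigma_N$ of slopes of the leaves is full of height $N$, so its splitting number is $N$.

Let $\mathcal F_0$ consist of the root, and obtain $\mathcal F_s$ from $\mathcal F_{s-1}$ by replacing $v_s$ with its children. Let $\mathcal A_s$ be the set of non-leaf vertices in $\mathcal F_s$.

The reason for the depth-first order is as follows. Apart from $v=v_s$, every vertex of $\mathcal A_{s-1}$ is the right child $v_j''$ of an ancestor $v_j$ of $v$, and $\omega_{v_j''}-\omega_v\in[\frac{14}{15}\delta_j,\delta_j]$. These differences form a lacunary sequence. We can therefore use the following inequality of Nagel, Stein and Wainger \cite{NSW}, which follows by duality from the Marcinkiewicz multiplier theorem. If $0<d_{j+1}\le d_j/8$ and $\widehat{f_j}$ is supported where $d_j/2\le-\xi_1/\xi_2\le2d_j$, then
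\begin{equation}\label{LP}
\Big\|\sum f_j\Big\|_4\lesssim\Big\|\Big(\sum|f_j|^2\Big)^{1/2}\Big\|_4 .
\end{equation}

\subsection{An almost monotone quantity}

In this section, functions on the plane vanish outside the strip $0\le t\le1$. A \emph{configuration} on $\mathcal F_s$ is a family $(g_u)_{u\in\mathcal F_s}$ of nonnegative functions with $\sum g_u\le1_{[0,1]^2}$. Its line averages are
\[
\rho_u(t,y)=\int_0^1g_u\big(t',y+\omega_u(t'-t)\big)\,dt' .
\]
Put $z_u=g_u/\rho_u$, with $z_u=0$ where $\rho_u=0$. We use the truncations
\[
\psi(z)=\frac{Nz}{N+z},\qquad\varphi(z)=z\log\psi(z),\qquad\tilde g_u=\rho_u\psi(z_u)\le g_u .
\]
For a small absolute constant $\kappa\in(0,1)$, define
\begin{gather*}
\mathcal E_s=\sum_{u_1\ne u_2}\int\rho_{u_1}\rho_{u_2},\qquad
\mathcal H_s=\sum_u\int\rho_u\varphi(z_u),\qquad
\mathcal D_s=\sum_u\frac{\operatorname{depth}(u)}N\int g_u,\\
\mathcal Q_s=\int\Big(\sum_{u\in\mathcal A_s}\tilde g_u\Big)^2-\kappa\sum_{u\in\mathcal A_s}\int\tilde g_u^2+2\sum_{u\in\mathcal F_s\setminus\mathcal A_s}\int g_u .
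\end{gather*}
Unmarked sums run over $\mathcal F_s$. Since $-C\le\varphi(z)\le z\log N$, we have
\begin{equation}\label{budget}
|\mathcal H_s|+|\mathcal D_s|+|\mathcal Q_s|\lesssim\log N .
\end{equation}
For a large absolute constant $C_1$, put
\[
\Psi_s=\mathcal E_s-C_1\log N\,(\mathcal Q_s+8\mathcal H_s+\mathcal D_s).
\]

\begin{proposition}\label{step}
Fix $\delta_1,\dots,\delta_{s-1}$. Then $\limsup_{\delta_s\to0}\sup\Psi_s\le\sup\Psi_{s-1}$, where the suprema are over all configurations.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thin}, assuming Proposition \ref{step}]
Choose each $\delta_s$ so small that $\sup\Psi_s\le\sup\Psi_{s-1}+2^{-s}$. Since $\mathcal E_0=0$, the bound \eqref{budget} gives $\mathcal E_{2^N-1}\lesssim\log^2N$. Also $\sum\int\rho_u^2\le1$. Hence $\|\sum\rho_u\|_2\lesssim\log N$ for every configuration on the leaves. By duality and a dilation,
\begin{equation}\label{local}
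\int_{[0,1]^2}D^1_{\Sigma_N}f\lesssim\log N\,\|f\|_2 .
\end{equation}

We finish with Stein's method of random translations \cite{Ste}. The operator is local, so it suffices to treat $f\ge0$ supported in $[0,1]^2$. Then $E=\{D^1_{\Sigma_N}f>\lambda\}\subseteq[-1,2]^2$. Suppose $|E|>0$, and choose $n=\lceil1/|E|\rceil$ independent uniform vectors in $[-5,5]^2$. The corresponding translates of $E$ cover each point of $[0,1]^2$ with probability $\gtrsim1$. Fix a choice for which they cover area $\gtrsim1$ there. Applying \eqref{local} to the maximum of the translates of $f$ gives $\lambda\lesssim n^{1/2}\log N\,\|f\|_2$, as required.
\end{proof}

\subsection{Two families of strips}

The next lemma is the geometric input. Its proof uses the connectedness of the line, as in Kneser's inequality for sumsets.

\begin{lemma}\label{strips}
Let $J$ be a bounded interval, let $\delta>0$, and let $\alpha,\beta:\R\to[0,1]$ be measurable. For $t\in[0,1]$ put
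\begin{align*}
p(t)&=\int_J\alpha(y)\beta(y-\delta t)\,dy,\\
q(t)&=\delta+p(t)+\int_J\big(\alpha(y)+\beta(y-\delta t)-1\big)^2dy .
\end{align*}
If $0\le w\le N$ and $\int_0^1w\ge\frac14$, then $\sup p\lesssim\log N\int_0^1w^2q$.
\end{lemma}

\begin{proof}
Let $\mathsf A=J\cap\{\alpha>\frac12\}$ and $\mathsf B=J\cap\{\beta\le\frac12\}$, and put
\[
e(t)=\delta+\int_{J\setminus\mathsf A}\alpha+\int_{\mathsf B}\beta+|\mathsf A\,\triangle\,(\mathsf B+\delta t)| .
\]
Then $p(t)\le e(t)\lesssim q(t)$. To see the second inequality, consider $ab+(a+b-1)^2$ for $a,b\in[0,1]$. It is $\gtrsim1$ if both numbers exceed $\frac12$ or neither does, and it is at least $\frac12\min(a,b)$ otherwise.

The pseudometric $d(t,t')=|(\mathsf B+\delta t)\triangle(\mathsf B+\delta t')|$ is continuous and translation invariant, and $|e(t)-e(t')|\le d(t,t')$. Suppose that $T=\{q\le\varepsilon\}$ has positive measure. Its $d$-diameter is $O(\varepsilon)$. Choose a maximal collection $t_1,\dots,t_n\in[0,1]$ with the sets $t_i+T$ disjoint, so that $n\le2/|T|$. Every $t\in[0,1]$ lies in some $t_i+T-T$, and hence within $d$-distance $O(\varepsilon)$ of $t_i$.

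Since $[0,1]$ is connected, its $d$-diameter is therefore $O(n\varepsilon)$. Thus $p^*:=\sup p\le\sup e\lesssim\varepsilon/|T|$. Assuming $p^*>0$, we have shown that
\[
|\{q\le\varepsilon\}|\le C\varepsilon/p^*\qquad(\varepsilon>0).
\]
Take $\varepsilon_0=p^*/(8CN)$. Then $\int_{q>\varepsilon_0}w\ge\frac18$. Summing over dyadic values of $q$ gives $\int_{q>\varepsilon_0}q^{-1}\lesssim(\log N)/p^*$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{step}}

Let $v=v_s$. Take a sequence $\delta=\delta_s\to0$ and a sequence of configurations $(G_u)$ on $\mathcal F_s$. We suppress the index of the sequence. Write $R_u,Z_u,Y_u$ for the associated functions $\rho_u,z_u,\tilde g_u$, and define $G_v,R_v,Y_v$ by adding the functions for $v'$ and $v''$.

Pass to a subsequence along which all the bounded sequences below converge, weakly in $L^2$ in the case of functions. Write $\langle f\rangle$ for the weak limit of a sequence $f$, and $f^\circ=f-\langle f\rangle$. \emph{In this proof, an integral over the plane, or a norm, of a sequence stands for its limit.}

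The functions $g_u=\langle G_u\rangle$ form a configuration on $\mathcal F_{s-1}$, with $\rho_u=\langle R_u\rangle$. Put $w_u=\psi(z_u)$. For $u=v',v''$, set $z_u=z_v$ and $w_u=w_v$. Let $\Delta\mathcal E=\lim\mathcal E_s(G)-\mathcal E_{s-1}(g)$, and similarly for the other functionals. We must prove that $\Delta\Psi\le0$. Set
\[
\mathsf I=\Delta\mathcal H,\qquad\mathsf U=\|Y_v-\tilde g_v\|_2^2,\qquad\mathsf O=\int Y_{v'}Y_{v''} .
\]
Note that $\Delta\mathcal D=N^{-1}\int g_v\ge0$. It suffices to show that $\mathsf I\ge0$ and that
\begin{align}
\kappa(\mathsf U+\mathsf O)&\le\Delta\mathcal Q+7\mathsf I,\label{goal1}\\
\Delta\mathcal E&\lesssim\log N\,(\mathsf U+\mathsf O+\mathsf I)+\Delta\mathcal D.\label{goal2}
\end{align}

\subsubsection*{Step 1: The entropy increment}
Direct calculation gives $\varphi'=\log\psi+N/(N+z)$ and $\varphi-z\varphi'=-\psi$. It follows that, for $z_0>0$,
\begin{align*}
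\varphi(z)-\varphi(z_0)-\varphi'(z_0)(z-z_0)
&=\Big(1+\frac zN\Big)\Big(\psi(z)\log\frac{\psi(z)}{\psi(z_0)}-\psi(z)+\psi(z_0)\Big)\\
&\ge\Big(1+\frac zN\Big)\Big(\sqrt{\psi(z)}-\sqrt{\psi(z_0)}\Big)^2 .
\end{align*}
Take $z=Z_u$ and $z_0=\max(z_u,\varepsilon)$, multiply by $R_u$, and integrate. The tangent terms are linear in $(G_u,R_u)$ with fixed bounded coefficients, so they pass to the weak limit. Letting $\varepsilon\to0$ gives
\begin{equation}\label{hell}
\sum_{u\in\mathcal F_s}\int\Big(1+\frac{Z_u}N\Big)h_u\le\mathsf I,\qquad
h_u=\big(\sqrt{Y_u}-\sqrt{w_uR_u}\big)^2 .
\end{equation}
Next, $\varphi''=N^2/(z(N+z)^2)$ and $\psi''=-2N^2/(N+z)^3$. Thus $-\psi$ and $2\varphi+\psi$ are convex. The same tangent argument applied to these functions gives
\begin{equation}\label{defect}
\langle Y_u\rangle\le\tilde g_u\quad(u\in\mathcal F_{s-1}),\qquad
\sum_{u\in\mathcal F_{s-1}}\int\big(\tilde g_u-\langle Y_u\rangle\big)\le2\mathsf I .
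\end{equation}

\subsubsection*{Step 2: Directed sequences}
Let $f$ be a uniformly bounded sequence supported in a fixed bounded set. Call it \emph{$\omega$-directed} if, for some sequence of slopes $\theta\to\omega$,
\[
\lim_{r\to0}\ \limsup\ \sup_{|\tau|\le r}\|f(\cdot+\tau(1,\theta))-f\|_2=0,
\]
where the $\limsup$ is along the sequence. Any Lipschitz function of $R_u$ and of fixed bounded functions is directed, if it has bounded support and $u\in\mathcal F_s$.

If $f$ is $\omega$-directed, Plancherel's theorem shows that $\widehat{f^\circ}$ has small $L^2$ mass outside a wide strip $|\xi_1+\theta\xi_2|\le2/r$. Weak convergence shows that its mass on bounded sets tends to zero. Hence its mass outside any open double cone about the line $\xi_1=-\omega\xi_2$ tends to zero. In particular,
\begin{equation}\label{indep}
\int f_1f_2=\int\langle f_1\rangle\langle f_2\rangle
\end{equation}
for directed sequences with different limiting slopes. It follows that
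\begin{equation}\label{dE}
\Delta\mathcal E=2\int R_{v'}R_{v''} .
\end{equation}

\subsubsection*{Step 3: Proof of \eqref{goal1}}
In this step unmarked sums run over $\mathcal A_{s-1}$. We claim that
\begin{equation}\label{orth}
\sum\|Y_u^\circ\|_2^2\lesssim\Big\|\sum Y_u^\circ\Big\|_2^2+\mathsf I .
\end{equation}
Put $X_u=\min(1,w_uR_u)$ for $u\in\mathcal F_s$, and $X_v=X_{v'}+X_{v''}$. For $u\in\mathcal F_s$ we have $Y_u\le1$, so
\[
|X_u-Y_u|^2\le4h_u,\qquad|X_u-Y_u|\le2\sqrt{Y_uh_u}+h_u .
\]
Let $h=\sum_{u\in\mathcal F_s}h_u$. Since $\sum Y_u\le1$, we get $\sum|X_u-Y_u|\le2\sqrt h+h$. The weak limits obey the same bound with $\langle h\rangle$ in place of $h$. By \eqref{hell},
\begin{equation}\label{XY}
\sum\|X_u^\circ-Y_u^\circ\|_2^2+\int\min\Big(1,\Big|\sum(X_u^\circ-Y_u^\circ)\Big|^2\Big)\lesssim\mathsf I .
\end{equation}

Let $X=\sum X_u^\circ$ and $\sigma^2=\sum\|X_u^\circ\|_2^2$. By \eqref{indep}, $\|X\|_2^2=\sigma^2$. By Step 2, each $X_u^\circ$ differs from its projection to a fixed narrow cone by a sequence tending to zero in $L^2$. The difference is bounded in $L^8$, so it also tends to zero in $L^4$. After a shear we apply \eqref{LP} to the terms $u\ne v$, and add the term $v$ by the triangle inequality. This gives
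\[
\|X\|_4^4\lesssim\int\Big(\sum(X_u^\circ)^2\Big)^2 .
\]
The diagonal terms contribute at most $4\sigma^2$. Each off-diagonal term involves some $u\ne v$, for which $(X_u^\circ)^2$ is directed. Moreover
\[
(X_{u_1}^\circ)^2\le2\big(X_{u_1}+\langle X_{u_1}\rangle\big),\qquad
\sum\langle X_{u_1}\rangle\le\sum\tilde g_{u_1}\le1 .
\]
So \eqref{indep} gives $\int(X_u^\circ)^2\sum_{u_1\ne u}(X_{u_1}^\circ)^2\le4\|X_u^\circ\|_2^2$ for $u\neq v$. Hence $\|X\|_4^4\lesssim\sigma^2$.

Now use $X^2\le T\min(1,X^2)+X^4/T$ with a large constant $T$. We obtain $\sigma^2\lesssim\int\min(1,X^2)$. Together with \eqref{XY}, this proves \eqref{orth}.

Choose $\kappa$ so that $2\kappa\sum\|Y_u^\circ\|_2^2\le\|\sum Y_u^\circ\|_2^2+\mathsf I$. If $v',v''$ are leaves, counting them as members of $\mathcal A_s$ can only decrease $\mathcal Q_s$, so we may count them as such. Expand the squares, using \eqref{defect} and $Y_{v'}^2+Y_{v''}^2=Y_v^2-2Y_{v'}Y_{v''}$. We find
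\begin{align*}
\Delta\mathcal Q&\ge-4\mathsf I+\Big\|\sum Y_u^\circ\Big\|_2^2-\kappa\sum\|Y_u^\circ\|_2^2+2\kappa\mathsf O\\
&\ge\kappa\|Y_v^\circ\|_2^2+2\kappa\mathsf O-5\mathsf I .
\end{align*}
Finally $\mathsf U\le\|Y_v^\circ\|_2^2+2\mathsf I$ by \eqref{defect}. This proves \eqref{goal1}.

\subsubsection*{Step 4: Proof of \eqref{goal2}}
Shear so that $\omega_v=0$, and abbreviate $a=R_{v'}$, $b=R_{v''}$, $\rho=\rho_v$, $w=w_v$. Then $a$ and $\rho$ depend only on $y$, and $b$ depends only on $y-\delta t$. All three lie in $[0,1]$. Also $w\le N$ and $w\rho=\tilde g_v\le1$. By \eqref{dE} we must bound $\int ab$. Let $W(y)=\int_0^1w\,dt$.

Put $h^*=(1+Z_{v'}/N)h_{v'}$. Since $Y_{v'}\le2wa+2h_{v'}$ and $aZ_{v'}=G_{v'}\le1$,
\[
G_{v'}=(1+Z_{v'}/N)Y_{v'}\le2wa+2w/N+2h^* .
\]
Integrating in $t$ shows that $a\le1/N+4\int_0^1h^*dt$ wherever $W\le\frac14$. By \eqref{hell}, these lines contribute at most $\Delta\mathcal D+4\mathsf I$ to $\int ab$.

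On the remaining lines, put $\hat a=\min(a,\rho)$ and $\hat b=\min(b,\rho)$. Then
\begin{equation}\label{three}
ab\le4\hat a\hat b+4(a-\rho)_+^2+4(b-\rho)_+^2 .
\end{equation}
Let $\Theta(r)=\min(|r|,r^2)$, which is comparable to a convex function. We have $|wa-Y_{v'}|\le2\sqrt{h_{v'}}+h_{v'}$, and similarly for $b$. Hence
\begin{equation}\label{theta}
\int\Theta\big(w(a+b-\rho)\big)\lesssim\mathsf U+\mathsf I .
\end{equation}
Since $|a+b-\rho|\ge(a-\rho)_+$, Jensen's inequality in $t$ gives
\[
\int_{\{W>1/4\}}(a-\rho)_+^2\lesssim\mathsf U+\mathsf I .
\]
The same bound holds for $b$. Indeed, the substitution $y\mapsto y+\delta t$ makes $b$ independent of $t$, and changes the fixed functions $w$, $\rho$ and $1_{\{W>1/4\}}$ by $o(1)$ in $L^1$.

It remains to bound the first term of \eqref{three}. We have $|\hat a+\hat b-\rho|\le\min(\rho,|a+b-\rho|)$. Also $w\hat a\le\min(1,2Y_{v'}+2h_{v'})$, and similarly for $\hat b$. With \eqref{theta} and \eqref{hell}, this gives
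\[
\int w^2\big(\hat a\hat b+(\hat a+\hat b-\rho)^2\big)\lesssim\mathsf U+\mathsf O+\mathsf I .
\]
So \eqref{goal2} will follow from
\begin{equation}\label{last}
\int_{\{W>1/4\}}\hat a\hat b\lesssim\log N\int_{\{W>1/4\}}w^2\big(\hat a\hat b+(\hat a+\hat b-\rho)^2\big).
\end{equation}
Both integrands are Lipschitz in $(w,\rho)$, uniformly in $a,b$. We may therefore approximate the map $y\mapsto(w(\cdot,y),\rho(y))$ on $\{W>\frac14\}$, in $L^1$, by step functions with values in its range. This reduces \eqref{last} to a fixed interval $J$ on which $w=w(t)$ and $\rho>0$ is constant. There it follows from Lemma \ref{strips}, applied to $\hat a/\rho$ and $\hat b/\rho$, on letting $\delta\to0$. \qed

\section{From one length to all lengths}\label{s4}

We prove Theorem \ref{alllengths} by repeating a set $\Sigma_n$ at many scales. For each fixed length, Theorem \ref{thin} makes large interactions exponentially unlikely. A union bound then covers all lengths, in the same way that Katz's union bound \cite{Ka} covers all slopes.

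\subsection{The slope set and the range of lengths}

Let $\gamma$ be half the smallest $\delta_s$ used for $\Sigma_n$, and put
\[
\Omega=\Sigma_n+\gamma\Sigma_n+\dots+\gamma^{m-1}\Sigma_n .
\]
This set is full of height $mn$. For $\omega\in\Omega$, let the \emph{prefix} $\omega_b$ be the sum of its first $b$ terms. Then $0\le\omega-\omega_b\le2^{-9}\gamma^b$.

Write $\theta\sim_b\omega$ if $\theta_b=\omega_b$ and $\theta_{b+1}\ne\omega_{b+1}$. In that case $|\theta-\omega|$ and $|\theta-\omega_{b+1}|$ are both within a factor $2$ of a number $\gamma^b\delta_s\ge2\gamma^{b+1}$. For given $\omega$ and $b$, only $n$ values of $s$ occur.

Let $2^{-r}=\gamma^m$. We first show that it is enough to treat $r$ consecutive dyadic lengths. Suppose $2^{-(j+1)r}<\ell\le2^{-jr}$. With $\chi$ as in Lemma \ref{switch}, split
\[
\widehat f=\chi(2^{-jr}\xi_2)\widehat f+\widehat{f_j}+\big(1-\chi(2^{-(j+2)r}\xi_2)\big)\widehat f .
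\]
On the first part, $B_{\omega,\ell}$ is dominated by the strong maximal function of $f$. On the third part, it is dominated by $D_{\{\omega\}}VP_\omega f$, where $P_\omega$ is the Fourier projection to the cone $|\xi_1/\xi_2+\omega|\le2^{-r}$. These cones are disjoint. So both parts give maximal operators of $L^2$ norm $O(1)$.

For the middle part, $\sum_j\|f_j\|_2^2\lesssim\|f\|_2^2$ and $B_{\omega,\ell}\lesssim\sum_{i\ge0}2^{-i}A_{\omega,2^i\ell}$. By dilation invariance, $\|D_\Omega\|_w$ is thus at most a constant times one plus the weak norm for the lengths $\ell\in\{1,\frac12,\dots,2^{1-r}\}$.

Adopt the notation of Section \ref{setup} for these lengths, and write $\omega(x)=\omega$, $\ell(x)=\ell$ on $E_{\omega,\ell}$. For $x\in E'$, $0\le b<m$ and \emph{any} of the $r$ lengths $\ell$, put
\[
Y_b^\ell(x)=\sum_{\theta\sim_b\omega(x)}\ \sum_{L\ge\ell}V_{\ell|\omega(x)-\theta|}A_{\theta,2L}1_{E_{\theta,L}}(x).
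\]
The radii fall into $n$ classes of comparable size, so $Y_b^\ell\lesssim n\,VF\lesssim n$. By \eqref{vert},
\begin{equation}\label{GY}
\sum_{\omega\ne\theta}\Gamma(\omega,\theta)\le2\int_{E'}\sum_bY_b^{\ell(x)}(x)\,dx .
\end{equation}

\subsection{A filtration for each length}

For a prefix $u$ of length $b$, let $E'_u$ and $F_u$ correspond to the set of slopes with that prefix. Put
\[
R_u(x,h)=x+\{(s,us+\tau):|s|\le h,\ |\tau|\le\gamma^bh\}.
\]
Call $x\in E'_u$ \emph{$b$-regular} if $\int_RF_u\le n^{1/3}|E'_u\cap R|$ for every $R=R_u(x,h)$. By the Besicovitch covering theorem, the points of $E'$ that are not $b$-regular have measure $O(n^{-1/3}|E|)$.

Fix $\ell$. For each of the two coordinates, fix either the dyadic grid or its translate by $\frac13$. For $x=(t,y)\in E'$, let $I$ be the grid interval of length $\ell$ containing $t$, with left endpoint $t_I$. Define the intercept $y(x)=y-\omega(x)(t-t_I)$.

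Let $\mathcal G_b$ be the partition of $E'$ according to $I$, the prefix $\omega(x)_b$, and the grid interval $J$ of length $\ell\gamma^b$ containing $y(x)$. These partitions form a filtration. We give $E'$ normalized Lebesgue measure.

Call $x$ \emph{$b$-good} if it is $b$-regular, and both $t$ and $y(x)$ lie in the closed middle two thirds of their intervals $I$ and $J$. Since $\dist(\frac13,2^{-k}\mathbb Z)=\frac13 2^{-k}$ for $k\ge0$, every $b$-regular point is $b$-good for one of the four choices of grids.

Let $Z_b(x)$ be the supremum of $Y_b^\ell$ over the $b$-good points in the $\mathcal G_{b+1}$-atom of $x$, or $0$ if there are none. It is $\mathcal G_{b+1}$-measurable, and $0\le Z_b\lesssim n$.

\begin{proposition}\label{block}
We have $\mathbb E(Z_b\mid\mathcal G_b)\lesssim n^{2/3}\log n$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{alllengths}, assuming Proposition \ref{block}]
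The irregular points contribute $O(mn^{2/3}|E|)$ to \eqref{GY}. There are $4r$ choices of length and grids. For each of them, $\sum_b(Z_b-\mathbb E(Z_b\mid\mathcal G_b))$ is a martingale with $m$ increments of size $O(n)$. By Azuma's inequality, the maximum of these $4r$ sums has expectation $O(n\sqrt{m\log r})$. Hence \eqref{red} and \eqref{GY} give
\[
\|D_\Omega\|_w^2\lesssim mn^{2/3}\log n+n\sqrt{m\log r},\qquad r=m\log_2(1/\gamma).
\]
Divide by $\spl(\Omega)=mn$. Choose first $n$ large and then $m$ large.
\end{proof}

\subsection{Proof of Proposition \ref{block}}

Fix an atom $Q$ of $\mathcal G_b$ with data $I,u,J$, and put $\eta=\ell\gamma^b$. Let $Q^*$ be its set of $b$-good points, which we may assume nonempty. Distances from points to lines are measured vertically.

Define a measure $\mu$ on lines by giving the lines of slope $\theta$ through $(t_I,y)$ the density $\sum_{L\ge\ell}A_{\theta,3L}1_{E_{\theta,L}}(t_I,y)\,dy$. At every point of such a line over $I$, this density is $\gtrsim\sum_{L\ge\ell}A_{\theta,2L}1_{E_{\theta,L}}$ and $\lesssim F_{\{\theta\}}$. So for $x\in Q$ and $h>0$,
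\begin{gather}
\mu\{\mathsf L:\dist(x,\mathsf L)\le h\}\lesssim h,\label{growth}\\
Y_b^\ell(x)\lesssim\int_{\theta\sim_b\omega(x)}\frac{1[\dist(x,\mathsf L)\le\ell|\omega(x)-\theta|]}{\ell|\omega(x)-\theta|}\,d\mu(\mathsf L),\label{lines}
\end{gather}
where $\theta$ is the slope of $\mathsf L$. Let $\nu$ be the restriction of $\mu$ to the lines with prefix $u$ that pass within $2^{-9}\eta$ of a point of $Q^*$. These include all lines counted in \eqref{lines} for $x\in Q^*$.

\subsubsection*{Step 1: The mass of $\nu$}
Let $x\in Q^*$ and $R=R_u(x,\ell/10)$. Since $x$ is good, $E'_u\cap R\subseteq Q$, and so $\int_RF_u\le n^{1/3}|Q|$. Every line with prefix $u$ that passes within $\eta/20$ of $x$ runs along the whole length of $R$. These lines therefore have $\mu$-measure $O(n^{1/3}|Q|/\ell)$.

Choose $O(1)$ points of $Q^*$ whose intercepts are $\eta/100$-dense among the intercepts of $Q^*$. Every line of $\nu$ passes within $\eta/20$ of one of them. Thus
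\begin{equation}\label{mass}
\ell\,\|\nu\|\lesssim n^{1/3}|Q| .
\end{equation}

\subsubsection*{Step 2: Thickening the lines}
Put $h(\mathsf L)=\max(\gamma\eta,\dist(Q^*,\mathsf L))$. Let $\mathsf L^*$ be the set of points over $40I$ within distance $h(\mathsf L)$ of $\mathsf L$, and define
\[
g=\int\frac{1_{\mathsf L^*}}{h(\mathsf L)}\,d\nu(\mathsf L).
\]
Fix $\mathsf L$, and a point $x_{\mathsf L}\in Q^*$ within $2h(\mathsf L)$ of it. For a line $\mathsf L_1$ of slope $\theta_1$ with $h(\mathsf L_1)\le h(\mathsf L)$, let $\Delta=\max(h(\mathsf L),\ell|\theta-\theta_1|)$. Then
\[
\frac{|\mathsf L^*\cap\mathsf L_1^*|}{h(\mathsf L)h(\mathsf L_1)}\lesssim\frac\ell\Delta\,1[\dist(x_{\mathsf L},\mathsf L_1)\le C\Delta].
\]
Up to constant factors, $\Delta$ takes at most $n+1$ values as $\mathsf L_1$ varies. By \eqref{growth} and \eqref{mass},
\[
\|g\|_2^2\lesssim n\ell\|\nu\|\lesssim n^{4/3}|Q| .
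\]

\subsubsection*{Step 3: Application of Theorem \ref{thin}}
Let $x\in Q$, let $x_1\in Q^*$ lie in the same $\mathcal G_{b+1}$-atom, and put $\omega^*=\omega(x)_{b+1}$. Let $\mathsf L$ be counted in \eqref{lines} for $x_1$, and put $d=\ell|\omega(x_1)-\theta|\ge\gamma\eta$. Then $h(\mathsf L)\le d$.

The line through $x$ with slope $\omega^*$ passes within $2d$ of $x_1$, and its slope differs from $\theta$ by an amount between $d/(4\ell)$ and $4d/\ell$. It therefore crosses $\mathsf L^*$ completely within horizontal distance $17\ell$ of $x$. So
\[
A_{\omega^*,20\ell}\big(1_{\mathsf L^*}/h(\mathsf L)\big)(x)\gtrsim1/d .
\]
Integrating over $\mathsf L$ and taking the supremum over $x_1$, we get
\[
Z_b(x)\lesssim\max_{\omega\in u+\gamma^b\Sigma_n}A_{\omega,20\ell}\,g(x).
\]
A linear change of variables turns this maximal operator into $D^1_{\Sigma_n}$. By Theorem \ref{thin} and Kolmogorov's inequality,
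\[
\int_QZ_b\lesssim\log n\,|Q|^{1/2}\|g\|_2\lesssim n^{2/3}\log n\,|Q| .
\]
This proves the proposition. \qed

\appendix
\section{Lacunarity order and splitting number}

We prove Corollary \ref{cor}. Let $K=C/(1-\lambda)$, with $C$ large. We claim that if $U\in\Lambda(N,\lambda)$ and $P$ is full of height $h$, then
\begin{equation}\label{count}
\#(U\cap P)\le K^N2^{h/2}.
\end{equation}
This is clear for $N=0$. For the inductive step, let $\alpha$ be the limit of the sequence associated with $U$. If an extreme point of the sequence lies in no gap, count it as an additional one-point gap.

At depth $j$, the set $P$ divides into $2^j$ branches, each full of height $h-j$. Call a branch with more than one point \emph{near} if the smallest dyadic interval $Q$ containing it satisfies $\dist(Q,\alpha)<|Q|$. The parent of a near branch is near. A near branch has two near children only if $\alpha\in Q$. So there are at most $j+1$ near branches at depth $j$. Consequently $P$ is a union of branches that are not near, with at most $2j+2$ at each depth $j$.

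On such a branch, the distance to $\alpha$ varies by a factor of at most $2$. The branch therefore meets $O(1/(1-\lambda))$ gaps. Its intersection with one gap is a run of consecutive points of $P$, and so is a union of branches with at most two of each height. By induction this intersection contains $O(K^{N-1}2^{(h-j)/2})$ points of $U$. Summing over the gaps, the branches and $j$ proves \eqref{count}.

If $P\subseteq\Omega\in\Lambda(N,\lambda;R)$, then \eqref{count} gives $2^h\le RK^N2^{h/2}$. Hence
\[
\spl(\Omega)\lesssim N\log\frac1{1-\lambda}+\log R,
\]
and Theorem \ref{upper} gives the upper bound.

For the lower bound, let $q=\lfloor1/(1-\lambda)\rfloor\ge2$. Induction, using the sequence
\[
q^N,\ (q-1)q^{N-1},\ \dots,\ q^{N-1},\ \tfrac12q^{N-1},\ \tfrac14q^{N-1},\ \dots,
\]
shows that $\{0,\dots,q^N-1\}\in\Lambda(N,\lambda)$. So $\Lambda(N,\lambda;R)$ contains a set of $Rq^N$ equispaced slopes. A Perron tree and \eqref{test} complete the proof. \qed

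\end{document}
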